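\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[textwidth=160mm,textheight=238mm,centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sC}{\mathsf C}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\ubox}{\overline{\dim}_{B}}

\begin{document}
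\title[Dimension drop for invariant random graphs]{Dimension drop for harmonic measures in arbitrary invariant random graphs on real hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider simple random walk with positive speed on an ergodic unimodular random graph in $\HH^d$. We prove that the dimension of the harmonic measure is strictly less than the packing dimension of its support, as soon as the number and the total length of the edges at the root are integrable. No independence or periodicity is assumed. In particular, harmonic measure is singular for every invariant Voronoi tessellation satisfying these moment conditions, which answers a question of Sakamoto. The theorem also covers weighted and nonreversible walks, invariant percolation clusters and circle packings. Integrability cannot be replaced by local finiteness: we construct a locally finite invariant random network whose harmonic measure is absolutely continuous.
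\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $X=\HH^d$ with $d\ge2$, and give $\partial X=S^{d-1}$ its round metric. If a random walk on a graph drawn in $X$ converges to the boundary, the law $\nu$ of its limit is called the \emph{harmonic measure}. The measure $\nu$ is \emph{exact dimensional}, of dimension $\dim\nu$, if
\[
\lim_{r\to0}\frac{\log\nu(B(\eta,r))}{\log r}=\dim\nu\qquad\text{for $\nu$-almost every $\eta$.}
\]
One speaks of \emph{dimension drop} when $\dim\nu$ is smaller than the dimension of the set of available limit points. Lyons, Pemantle and Peres \cite{LPP} proved dimension drop for Galton--Watson trees. Its counterpart for finitely supported walks on discrete groups is the singularity conjecture of Kaimanovich and Le Prince \cite{KLP}.

For the Poisson--Voronoi tessellation of $\HH^2$, Benjamini, Paquette and Pfeffer \cite{BPP} conjectured that $\nu$ is singular with respect to Lebesgue measure. Carrasco, Lessa and Paquette \cite{CLP} proved dimension drop in $\HH^d$ at low intensity. Sakamoto \cite{Sak24} showed that $\dim\nu$ is the ratio $h/l$ of entropy to speed for general invariant percolations and Voronoi tessellations. He asked when the dimension drops for an invariant percolation, and whether $\nu$ is singular for \emph{every} invariant Voronoi tessellation of $\HH^d$ \cite[Questions 1.5 and 1.6]{Sak24}. He has since proved singularity for Poisson processes of any intensity, using insertion tolerance \cite{Sak26}.

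We show that dimension drop in $\HH^d$ needs no special property of the law of the graph. Invariance and a first moment condition on the edges are enough.

\subsection{Invariant Voronoi tessellations and percolations}
Fix a base point $o\in X$. The Delaunay graph of a discrete subset of $X$ joins two points when their Voronoi cells meet.

\begin{theorem}\label{thm:voronoi}
Let $\mu_o$ be the Palm measure of an ergodic isometry-invariant point process of finite positive intensity on $\HH^d$. Assume that its Delaunay graph satisfies
\[
\E_{\mu_o}[\deg(o)]<\infty,\qquad \E_{\mu_o}\Big[\sum_{y\sim o}d_X(o,y)\Big]<\infty .
\]
Then the harmonic measure $\nu_\omega$ of simple random walk is almost surely exact dimensional, its dimension is deterministic, and
\[
0<\dim\nu_\omega<d-1.
\]
In particular, $\nu_\omega$ is almost surely singular with respect to Lebesgue measure.
\end{theorem}

These hypotheses are weaker than those of the dimension formula \cite[Theorem 1.3]{Sak24}. So Question 1.6 of that paper has a positive answer for all the tessellations of $\HH^d$ considered there, and they all satisfy $h<(d-1)l$.

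For percolation clusters, the right comparison is with the limit set $L(C)=\overline C\cap\partial X$. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension.

\begin{theorem}\label{thm:perc}
Let $\Gamma$ be a nonelementary convex cocompact group of isometries of $\HH^d$, and draw a Cayley graph of $\Gamma$ on a free orbit. Consider an ergodic $\Gamma$-invariant bond percolation with indistinguishable infinite clusters, on which simple random walk has positive speed. Then, almost surely on the event that the cluster $C$ of the identity is infinite,
\[
0<\dim\nu_\omega<\dim_PL(C).
\]
If the infinite cluster is unique, then $\dim\nu_\omega<\dim_HL(C)$.
\end{theorem}

Question 1.5 of \cite{Sak24} is phrased in terms of the word metric. In that metric equality can occur, as the regular tree shows. Theorem \ref{thm:perc} concerns the round metric, where it has no exceptions.

\subsection{Unimodular networks}
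Both results are cases of one theorem. A \emph{network in $X$} is a pair $\omega=(V,q)$, where $V\subset X$ is nonempty and has finitely many points in each bounded set, and $q\colon V\times V\to[0,\infty)$ satisfies
\[
\pi(x):=\sum_yq(x,y)=\sum_yq(y,x)\in(0,\infty).
\]
We require the Markov kernel $p(x,y)=q(x,y)/\pi(x)$ to be irreducible. Symmetric weights $q$ are conductances, and simple random walk is the symmetric case with $q\in\{0,1\}$. A random network with $o\in V$ is \emph{unimodular} if it obeys the mass-transport principle (Definition \ref{def:unimod}).

\begin{theorem}\label{thm:main}
Let $\omega$ be an ergodic unimodular random network in $\HH^d$. Assume the following:
\begin{itemize}
\item[(A)] $\E\big[\sum_yq(o,y)(1+d_X(o,y))\big]<\infty$, and the walk has positive speed in $X$.
\item[(B)] $\E\big[\sum_{y\colon q(o,y)>0}(1+d_X(o,y))\big]<\infty$.
\end{itemize}
Then either $\nu_\omega$ is almost surely a Dirac mass, or it is almost surely exact dimensional, with deterministic dimension, and
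\[
0<\dim\nu_\omega<\dim_P(\supp\nu_\omega)\le d-1 .
\]
The first alternative does not occur when $q$ is symmetric.
\end{theorem}

The theorem also applies to abstract random graphs that have a canonical embedding. Angel, Hutchcroft, Nachmias and Ray \cite{AHNR} proved that the exit measure of a circle packed unimodular hyperbolic triangulation has full support and no atoms. We show that it is singular.

\begin{corollary}\label{cor:packing}
Consider an infinite, simple, one-ended, ergodic unimodular planar triangulation with $\E[\deg]>6$ and $\E[\deg^2]<\infty$, circle packed in the unit disc. Then the exit measure of simple random walk on the unit circle is almost surely exact dimensional, with a deterministic dimension in $(0,1)$.
\end{corollary}

Condition (B) counts edges without their weights. For a walk driven by one measure on a group, it says that the graph is locally finite. It is therefore natural to expect local finiteness to suffice in random environments too. Our last result shows that it does not.

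\begin{theorem}\label{thm:example}
Let $\Gamma$ be a torsion-free cocompact lattice in $\Isom(\HH^d)$. There is an ergodic $\Gamma$-invariant random network on $\Gamma o$, with symmetric weights and satisfying \textup{(A)}, such that almost surely every vertex has finitely many neighbors and the harmonic measure has a bounded density with respect to Lebesgue measure.
\end{theorem}

\subsection{Outline of the proof}
The bi-infinite trajectories of the walk define a measure $M_\omega$ on pairs of boundary points, called the Na\"im current. Along an $M_\omega$-typical geodesic, the network looks stationary. We use this stationarity in place of Ancona's inequalities, which are not available in our generality.

Suppose that $\alpha=\dim\nu_\omega$ equals the packing dimension of the support. We first build a random conformal measure $\sigma$, and show that
\[
dM_\omega(\xi,\eta)=|\xi-\eta|^{-2\alpha}\,d\sigma'(\xi)\,d\sigma(\eta)
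\]
for some measure $\sigma'$. This step uses only (A).

Next we cut $X$ along a hyperplane, which splits $\partial X$ into hemispheres $D_-$ and $D_+$. The current defines an operator from functions on $D_+$ to functions on $D_-$, and this operator factors through the edges crossing the hyperplane. By (B), these edges have finite intensity, whereas the space of functions on $D_+$ has infinite dimension per unit volume of the hyperplane. A mass transport inside the hyperplane then shows that the operator has a kernel. On the other hand, unique continuation for the Riesz kernel $|\xi-\eta|^{-2\alpha}$ shows that it is injective. This contradiction proves Theorem \ref{thm:main}.

For Theorem \ref{thm:example}, we start from a discretization of Brownian motion with infinite range. We move its long edges to sparser and sparser sets of vertices, changing the current only by a constant factor each time.

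\subsection{Related works and open questions}
The singularity conjecture for cocompact Fuchsian groups was recently proved by B\'enard \cite{Ben} and by Kosenko and Tiozzo \cite{KT}. Bogachev \cite{Bog} extended the latter proof to cocompact Kleinian groups and certain lattices in higher dimensions. The idea of factoring the Na\"im kernel through a barrier, and comparing ranks with the Liouville kernel, is due to Kosenko and Tiozzo. They use Fourier analysis along the axis of a group element. Our networks may have no symmetries, and we use instead a von Neumann dimension count for the stabilizer of an arbitrary hyperplane. Finitely supported walks whose support generates a nonelementary discrete subgroup of $\Isom(\HH^d)$ as a semigroup form the deterministic case of Theorem \ref{thm:main}. For earlier results on dimension drop for groups, see \cite{GMM,GaL}.

The Na\"im current of a reversible chain goes back to \cite{Sil}. Sakamoto \cite{Sak26} constructed it for Poisson--Delaunay graphs, showed that it is locally finite, and compared it with the Liouville current under the assumption of absolute continuity. Section \ref{sec:current} carries out that construction in our setting. For hyperbolic groups, the link between maximal dimension and conformal measures is due to Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM}. Our conformal measure adapts Patterson's construction \cite{Pat}; see \cite{GeL} for invariant random subgroups. The stationary zooming in Section \ref{sec:frames} is in the spirit of the scenery flow \cite{Hoc}.

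The following questions are not settled here.

\begin{question}
Can $\dim_P$ be replaced by $\dim_H$ in Theorem \ref{thm:main}? Can (B) be weakened to finiteness of the expected degree?
\end{question}

\begin{question}
Does Theorem \ref{thm:main} hold in the other rank one symmetric spaces, which have no totally geodesic hypersurfaces?
\end{question}

\subsection{Organization of the paper}
Section 2 contains preliminaries. Section 3 develops the ergodic theory of the current, and Section 4 identifies the current when the dimension is maximal. Theorem \ref{thm:main} is proved in Section 5 and applied in Section 6. Theorem \ref{thm:example} is proved in Section 7.

\section{Preliminaries}

\subsection{Geometry of hyperbolic space}
Let $G=\Isom(X)$. This group is unimodular, and we normalize its Haar measure $dg$ to project to the volume of $X$. We identify $\overline X=X\cup\partial X$ with the closed unit ball centered at $o$, and write $\rho$ for the chordal distance on $\partial X$. The function $b_z(x)=d_X(x,z)-d_X(o,z)$ extends continuously to $z\in\overline X$, and
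\begin{equation}\label{eq:conformal}
\rho(g\xi,g\eta)^2=e^{-b_\xi(g^{-1}o)}e^{-b_\eta(g^{-1}o)}\rho(\xi,\eta)^2 .
\end{equation}
We also use the half-space model, with $\partial X=\R^{d-1}\cup\{\infty\}$ and $o=(0,1)$. Let $a_t\in G$ be the dilation by $e^{-t}$, and let $B_r=\{u\in\R^{d-1}\colon|u|\le r\}$. Then
\begin{equation}\label{eq:halfspace}
\rho(u,\infty)^2=\frac4{1+|u|^2},\qquad e^{-b_u(a_to)}=\frac{e^t(1+|u|^2)}{1+e^{2t}|u|^2}.
\end{equation}
For $g\in G$, the curve $t\mapsto ga_to$ is the geodesic from $g\infty$ to $g0$.

We need the continuous mass-transport principle, as in \cite{BS}.

\begin{lemma}\label{lem:mtp}
Let $Y=\HH^k$ with $k\ge1$, where $\HH^1=\R$. Let $\Pi$ be a Borel measure on $Y\times Y$ which is invariant under the diagonal action of $\Isom(Y)$. If $\Pi(A\times Y)<\infty$ for all balls $A$, then $\Pi(Y\times A)=\Pi(A\times Y)$ for all balls $A$.
\end{lemma}

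\begin{proof}
The group $\Isom(Y)$ is unimodular and $\Pi$ is $\sigma$-finite. By Tonelli's theorem,
\[
\vol(A)\,\Pi(A\times Y)=\int\Pi(A\times h^{-1}A)\,dh=\int\Pi(hA\times A)\,dh=\vol(A)\,\Pi(Y\times A).\qedhere
\]
\end{proof}

\subsection{Unimodular networks}
Let $\Omega$ be the standard Borel space of networks in $X$, with its natural $G$-action.

\begin{definition}\label{def:unimod}
A probability measure $\mu_o$ on $\{\omega\in\Omega\colon o\in V\}$, with expectation $\E$, is \emph{unimodular} if
\[
\E\sum_{y\in V}f(\omega,o,y)=\E\sum_{y\in V}f(\omega,y,o)
\]
for every $G$-invariant Borel function $f\ge0$. It is \emph{ergodic} if every $G$-invariant Borel subset of $\Omega$ has measure $0$ or $1$.
\end{definition}

It is convenient to forget the root. The resulting measure may be infinite, as happens for percolation with infinitely many infinite clusters.

\begin{lemma}\label{lem:unroot}
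If $\mu_o$ is unimodular, there is a $G$-invariant $\sigma$-finite measure $\mu$ on $\Omega$ such that
\begin{equation}\label{eq:campbell}
\int\sum_{x\in V}F(\omega,x)\,d\mu=\int_G\E[F(g\omega,go)]\,dg
\end{equation}
for all Borel $F\ge0$. The measures $\mu$ and $\mu_o$ have the same $G$-invariant null sets.
\end{lemma}

\begin{proof}
Let $\kappa(\omega,\cdot)$ be the uniform distribution on the vertices closest to $o$, and define
\[
\mu(A)=\int_G\E[\mathbf 1_A(g\omega)\kappa(g\omega,go)]\,dg .
\]
Unimodularity applied to $f(\omega,x,y)=\int_GF(g\omega,gy)\kappa(g\omega,gx)\,dg$ gives \eqref{eq:campbell}. Taking $F(\omega,x)=\mathbf 1_A(h\omega)\kappa(h\omega,hx)$ gives $\mu(h^{-1}A)=\mu(A)$. Since $\int\#(V\cap B)\,d\mu=\vol(B)$ for every ball $B$, the measure $\mu$ is $\sigma$-finite. The last assertion follows from \eqref{eq:campbell} with $F=\mathbf 1_A(\omega)$.
\end{proof}

Until the end of Section 5, $\mu_o$ is ergodic and unimodular and satisfies (A). Condition (B) is first used in Section 5.

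\subsection{Random walks}
Let $\PP_x$ be the law of the path $w=(w_n)_{n\in\Z}$ with $w_0=x$, whose future has kernel $p$ and whose past is an independent chain with kernel $q(y,x)/\pi(x)$. The measure
\[
W_\omega=\sum_{x\in V}\pi(x)\PP_x
\]
is invariant under the shift $T$ of paths. Let $\widehat\PP$ be the probability measure on pairs $(\omega,w)$ proportional to $\pi(o)\,d\PP_o(w)\,d\mu_o(\omega)$.

\begin{lemma}\label{lem:zeroone}
For every $G$-invariant Borel function $F$, the sequence $F(\omega,T^nw)$ is stationary under $\widehat\PP$. An event that is invariant under $G$ and $T$, and depends only on $\omega$ and $(w_n)_{n\ge0}$, has probability $0$ or $1$.
\end{lemma}

\begin{proof}
For the first claim, take $F\ge0$ and apply unimodularity to
\[
f(\omega,x,y)=\int F\,\mathbf 1\{w_{-1}=x,\ w_0=y\}\,dW_\omega .
\]
For the second, let $A$ be such an event and put $u(x)=\PP_x(A)$. The martingale $u(w_n)$ is stationary and converges to $\mathbf 1_A$, so it equals $\mathbf 1_A$ for all $n\ge0$. By irreducibility, $u\equiv0$ or $u\equiv1$ on $V$. Ergodicity finishes the proof.
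\end{proof}

By Kingman's theorem and Lemma \ref{lem:zeroone}, $d_X(w_0,w_{\pm n})/n$ converges almost surely to a constant $l$, which is positive by (A). Also $d_X(w_n,w_{n+1})=o(|n|)$, by the Borel--Cantelli lemma. A sequence with these two properties stays within distance $o(n)$ of the point at distance $ln$ on a geodesic ray \cite[Theorem 7.2]{Kai}. Hence the limits $w_{\pm\infty}\in\partial X$ exist. They are distinct: otherwise $d_X(w_{-n},w_n)=o(n)$, although this variable has the law of $d_X(w_0,w_{2n})$.

Let $\nu_x^\pm$ be the law of $w_{\pm\infty}$ under $\PP_x$, so that $\nu_\omega=\nu^+_o$. By irreducibility, changing $x$ multiplies $\nu_x^\pm$ by a density bounded above and below. We write $\nu^\pm$ for these measures at some measurably chosen vertex. Transposing $q$ preserves our assumptions and exchanges $\nu^+$ and $\nu^-$.

\subsection{Dimensions and stationary sums}
We use the following standard facts.
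\begin{itemize}
\item[(F1)] Let $\lambda,\tau$ be Radon measures on $\R^k$. For $\lambda$-almost every $u$, the ratio $\tau(B(u,r))/\lambda(B(u,r))$ has a finite limit as $r\to0$, which is the density of the absolutely continuous part of $\tau$ \cite[Chapter 2]{Mat}. Hence equivalent measures have the same local dimensions almost everywhere. These local dimensions are almost everywhere at most $k$.
\item[(F2)] Let $\ubox$ denote upper box dimension. If $K\subset\R^k$ is compact and $\ubox(K\cap U)=\ubox K$ for all open $U$ meeting $K$, then $\dim_PK=\ubox K$ \cite[Corollary 3.9]{Fal}. One always has $\dim_HK\le\dim_PK$.
\item[(F3)] If $S_n$ are the partial sums of a stationary real sequence, then $\liminf S_n/n>0$ almost surely on the event $\{S_n\to\infty\}$ \cite{Kes}.
\end{itemize}

\section{Ergodic Theory of Na\"im Currents}

\subsection{The current}\label{sec:current}
Let $\chi(w)$ be the indicator that $d_X(o,w_n)$ attains its minimum for the first time at $n=0$. Since $\sum_n\chi\circ T^n=1$, every Borel function $F\ge0$ of the path satisfies
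\begin{equation}\label{eq:unfold}
\int F\,dW_\omega=\int\chi\sum_{n\in\Z}F\circ T^n\,dW_\omega .
\end{equation}

\begin{definition}
The \emph{Na\"im current} is the measure on $\partial^2X=\{(\xi,\eta)\colon\xi\ne\eta\}$ given by
\[
M_\omega(A)=\int\chi(w)\,\mathbf 1_A(w_{-\infty},w_{+\infty})\,dW_\omega(w).
\]
\end{definition}

By \eqref{eq:unfold}, we may replace $\chi$ by any rule that selects exactly one time on each path with endpoints in $A$. In particular, $M_{g\omega}=g_*M_\omega$.

A rule that selects at most one time gives a lower bound. Select the first visit to a vertex $x$, and let $e(x)=\PP_x(w_n\ne x\text{ for all }n<0)>0$. By the Markov property, conditioning the past not to return to $x$ does not change the law of its limit. Thus
\begin{equation}\label{eq:lower}
M_\omega\ge\pi(x)e(x)\,\nu^-_x\otimes\nu^+_x .
\end{equation}
Clearly $M_\omega\ll\nu^-\otimes\nu^+$. So $M_\omega$ is equivalent to $\nu^-\otimes\nu^+$.

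The map $g\mapsto(g\infty,g0)$ identifies $\partial^2X$ with the quotient of $G$ by $\{a_t\}\times O(d-1)$. We lift $M_\omega$ to a measure $m_\omega$ on $G$, using $dt$ and Haar probability measure in the fibers. Then $m_{g\omega}=g_*m_\omega$, and $m_\omega$ is invariant under right multiplication by $a_t$.

\begin{lemma}\label{lem:radon}
For every compact $K\subset G$, we have $\int m_\omega(K)\,d\mu<\infty$. In particular, $M_\omega$ is almost surely a Radon measure on $\partial^2X$.
\end{lemma}

\begin{proof}
The image $\bar m_\omega$ of $m_\omega$ under $g\mapsto go$ is the $M_\omega$-integral of the length measures of the geodesics. Given a path $w$, let $J(w)$ be the segment between the projections of $w_0$ and $w_1$ onto the geodesic $(w_{-\infty},w_{+\infty})$. Its length is at most $d_X(w_0,w_1)$, and the segments $J(T^nw)$ cover the geodesic. By \eqref{eq:unfold},
\[
\bar m_\omega\le\sum_{x\in V}\ell_x,\qquad\text{where}\quad\ell_x(A)=\pi(x)\int\operatorname{length}(J(w)\cap A)\,d\PP_x(w).
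\]
Apply Lemma \ref{lem:mtp} to $\int\sum_x\delta_x\otimes\ell_x\,d\mu$ and use \eqref{eq:campbell}. For each ball $A$, this gives
\[
\int\bar m_\omega(A)\,d\mu\le\vol(A)\,\E\sum_yq(o,y)d_X(o,y)<\infty.\qedhere
\]
\end{proof}

Choose a jointly measurable density $\Theta_\omega$ of $M_\omega$ with respect to $\nu^-\otimes\nu^+$, and put $M_\omega^\xi=\Theta_\omega(\xi,\cdot)\nu^+$. For $\nu^-$-almost every $\xi$, this is a Radon measure on $\partial X\setminus\{\xi\}$ equivalent to $\nu^+$. For each $h\in G$ and almost every $\xi$, the measures $M_{h\omega}^{h\xi}$ and $h_*M^\xi_\omega$ are proportional.

\subsection{Stationarity along geodesics}\label{sec:frames}
An \emph{extension} is a standard Borel $G$-space $\widetilde\Omega$ with an invariant measure $\widetilde\mu$ and an equivariant map $\widetilde\omega\mapsto\omega$ sending $\widetilde\mu$ to $\mu$. The space $\Omega$ itself is an example. On $\widetilde\Omega\times G$, let
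\[
d\sC=dm_\omega(g)\,d\widetilde\mu(\widetilde\omega),\qquad d\sQ=\varphi(g)\,d\sC,
\]
where $\varphi\in C_c(G)$ is a fixed nonnegative function making $\sQ$ a probability measure. We call a Borel map $F$ on $\widetilde\Omega\times G$ \emph{invariant} if, for each $h\in G$, we have $F(h\widetilde\omega,hg)=F(\widetilde\omega,g)$ $\sC$-almost everywhere. We usually omit $\widetilde\omega$ from the notation.

\begin{lemma}\label{lem:stationary}
If $F$ is invariant, then $(F(ga_t))_{t\in\R}$ is stationary under $\sQ$. An invariant $\sQ$-null set is $\sC$-null.
\end{lemma}

\begin{proof}
Let $F\ge0$ be bounded and invariant. By Lemma \ref{lem:radon}, the projection of $F\sC$ to $G$ is a left-invariant Radon measure. It is thus a multiple of Haar measure, which proves the second claim. It is also right-invariant, so
\[
\int\varphi(g)F(ga_t)\,d\sC=\int\varphi(ga_{-t})F(g)\,d\sC=\int\varphi(g)F(g)\,d\sC .
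\]
Functions of finitely many translates of an invariant map are again invariant, and the first claim follows.
\end{proof}

A stationary process with monotone paths is almost surely constant. This simple remark has two consequences.

\begin{lemma}\label{lem:atoms}
Either $\nu^+$ and $\nu^-$ are almost surely Dirac masses, or almost surely neither has an atom. If $q$ is symmetric, the second alternative holds.
\end{lemma}

\begin{proof}
The function $F(g)=M_\omega(\{g\infty\}\times gB_1)$ is invariant, and $F(ga_t)$ is nonincreasing, hence constant. Letting $t\to\pm\infty$, we find that
\[
M_\omega\big(\{\xi\}\times(\partial X\setminus\{\xi\})\big)=M_\omega(\{(\xi,\eta)\})<\infty
\]
for $M_\omega$-almost every $(\xi,\eta)$. So if $\nu^-$ has an atom, then $\nu^+$ is a Dirac mass. The same holds with the signs exchanged, and ergodicity gives the dichotomy. If $q$ is symmetric, then $\nu^-=\nu^+$, and this is not a Dirac mass because $w_{-\infty}\ne w_{+\infty}$.
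\end{proof}

\emph{From here to the end of Section 5, we assume that $\nu^\pm$ have no atoms.} Put $\Lambda=\Lambda_\omega=\supp\nu^+$. By ergodicity, $\dim_P\Lambda$ is deterministic.

\begin{lemma}\label{lem:minimal}
Let $Z$ be a nonempty closed subset of $\partial X$ depending measurably and equivariantly on the point of an extension. Then $\Lambda\subset Z$ almost everywhere. Moreover, $\supp\nu^-=\Lambda$ and $\dim_P\Lambda=\ubox\Lambda$.
\end{lemma}

\begin{proof}
The indicator of $\{Z\cap ga_tB_1\ne\varnothing\}$ is stationary and monotone in $t$, hence constant. So for almost every $(\xi,\eta)$, either $\eta\in Z$ or $Z=\{\xi\}$. The latter case is negligible, since $\nu^-$ has no atoms. Thus $\Lambda\subset Z$. Taking $Z=\supp\nu^-$ and then reversing time gives $\supp\nu^-=\Lambda$.

Now let $Z$ be the set of $\eta\in\Lambda$ such that $\ubox(\Lambda\cap U)=\ubox\Lambda$ for all neighborhoods $U$ of $\eta$. This set is closed and equivariant, and it is nonempty by compactness. Hence $Z=\Lambda$, and (F2) applies.
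\end{proof}

\subsection{Exact dimensionality}
Define a measure on $\R^{d-1}$ by
\[
\lambda_g=(g^{-1})_*M_\omega^{g\infty}.
\]
Up to a scalar factor it is an invariant map, and $\lambda_{ga_t}(B_r)=\lambda_g(B_{e^{-t}r})$. Almost everywhere, $0<\lambda_g(B_r)<\infty$ for all $r>0$.

\begin{proposition}\label{prop:exact}
There is a constant $\alpha>0$ such that $\nu^+$ is almost surely exact dimensional of dimension $\alpha$. The nonnegative stationary sequence
\[
\Delta_n=\log\lambda_g(B_{e^{-n}})-\log\lambda_g(B_{e^{-n-1}})
\]
is $\sQ$-integrable, and $\frac1n(\Delta_0+\dots+\Delta_{n-1})\to\alpha$ almost surely.
\end{proposition}

\begin{proof}
By the ergodic theorem, the averages converge in $[0,\infty]$ to a conditional expectation of $\Delta_0$. The limit is the local dimension of $M^{g\infty}_\omega$ at $g0$. By (F1), the local dimension of $\nu^+$ therefore exists $\nu^+$-almost everywhere, equals this limit, and is finite. Lemma \ref{lem:zeroone}, applied to the local dimension at $w_{+\infty}$, shows that it is a constant $\alpha$. Thus $\E_\sQ\Delta_0=\alpha$. If $\alpha=0$, then all $\Delta_n$ vanish and $\lambda_g$ has an atom at $0$, which we have excluded.
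\end{proof}

\subsection{Analytic functions on the support}

\begin{lemma}\label{lem:analytic}
Almost surely, there are a round sphere $S\subset\partial X$ of dimension at least one containing $\Lambda$, and a dense set of points $\eta\in\Lambda$, with the following property. Every real-analytic function on a neighborhood of $\eta$ in $S$ that vanishes on $\Lambda$ near $\eta$ vanishes identically near $\eta$.
\end{lemma}

\begin{proof}
The set $\Lambda_g=g^{-1}\Lambda\cap\R^{d-1}$ is an invariant map into the space of closed subsets of $\R^{d-1}$ with the Fell topology, and $\Lambda_{ga_t}=e^t\Lambda_g$. By Poincar\'e recurrence, almost everywhere there are $t_n\to\infty$ with $e^{t_n}\Lambda_g\to\Lambda_g$. This implies:
\begin{itemize}
\item[($*$)] If a nonzero analytic germ $F$ at $0\in\R^{d-1}$ vanishes on $\Lambda_g$ near $0$, then its lowest homogeneous term $P$ vanishes on all of $\Lambda_g$.
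\end{itemize}
Indeed, given $u\in\Lambda_g$, choose $u_n\in\Lambda_g$ with $e^{t_n}u_n\to u$. Then $0=e^{t_n\deg P}F(u_n)\to P(u)$.

By ($*$), the ideal of polynomials vanishing on $\Lambda_g$ is homogeneous. Fix a $\nu^-$-typical point $\xi$ and use a half-space chart in which $\xi=\infty$. We have shown that the real Zariski closure $Z$ of $\Lambda\setminus\{\xi\}$ is invariant under the dilations centered at $\eta$, for $\nu^+$-almost every $\eta$. Such points are dense in $\Lambda$. The dilations centered at $\eta$ and $\eta'$ generate all translations by real multiples of $\eta-\eta'$. Hence $Z$ is the affine hull of $\Lambda\setminus\{\xi\}$.

Let $S=Z\cup\{\xi\}$. Suppose that a nonzero analytic germ on $Z$ at a typical $\eta$ vanishes on $\Lambda$. Extend it to $\R^{d-1}$ by orthogonal projection onto $Z$. By ($*$), its lowest term vanishes on $\Lambda\setminus\{\xi\}$, hence on $Z$. This is a contradiction.
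\end{proof}

\section{Currents of Maximal Dimension}

The aim of this section is the following rigidity statement.

\begin{theorem}\label{thm:rigid}
Suppose that $\alpha=\dim_P\Lambda$. Then for $\mu$-almost every $\omega$ there is a probability measure $\sigma$ on $\partial X$, equivalent to $\nu^+$, such that $M^\xi_\omega$ is a positive multiple of $\rho(\xi,\cdot)^{-2\alpha}\sigma$ for $\nu^-$-almost every $\xi$.
\end{theorem}

\subsection{Random conformal measures}
Let $\mathcal P$ be the compact space of probability measures on $\overline X$. Given $\delta\ge0$, put
\[
Z_\sigma(x)=\int e^{-\delta b_z(x)}\,d\sigma(z),\qquad
g*\sigma=\frac{g_*\big(e^{-\delta b_{\cdot}(g^{-1}o)}\sigma\big)}{Z_\sigma(g^{-1}o)}.
\]
This defines a continuous action of $G$ on $\mathcal P$. We do not need to choose a conformal measure as a function of $\omega$. It is enough to find one on an extension.

\begin{proposition}\label{prop:PS}
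There are $\delta\in[0,\dim_P\Lambda]$ and a $G$-invariant measure $\widetilde\mu$ on $\Omega\times\mathcal P$ with first marginal $\mu$, such that $\sigma(\partial X)=1$ almost everywhere and
\begin{equation}\label{eq:nodrift}
\E_\sQ\Big[\log\frac{Z_\sigma(ga_1o)}{Z_\sigma(go)}\Big]=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $N_\omega\subset X$ be the $1$-neighborhood of the union of the geodesics with both ends in $\Lambda$. Let $\delta$ be the abscissa of convergence of $\int_{N_\omega}e^{-sd_X(o,z)}\,dz$. It is constant by ergodicity, and $\delta\ge0$ because $N_\omega$ has infinite volume. The set $N_\omega$ lies within bounded distance of the union of the rays from $o$ to $\Lambda$. So the volume of its part at distance between $n$ and $n+1$ from $o$ is at most a constant times the number of $e^{-n}$-balls needed to cover $\Lambda$. By Lemma \ref{lem:minimal}, $\delta\le\ubox\Lambda=\dim_P\Lambda$.

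We next choose one Patterson function for all $\omega$. Fix a probability measure equivalent to $\mu$. Let $R_1=0$, and choose $R_{k+1}\ge R_k+1$ so that
\[
\int_{N_\omega}\mathbf 1\{R_k\le d_X(o,z)<R_{k+1}\}\,e^{-(\delta-1/k)d_X(o,z)}\,dz\ge1
\]
with probability at least $1-2^{-k}$. Let $\psi$ be continuous with $\psi(0)=1$, and let $\log\psi$ have slope $1/k$ on $[R_k,R_{k+1}]$. For $s>\delta$, put
\[
k_s(x,z)=\psi(d_X(x,z))e^{-sd_X(x,z)},\qquad I_s(x)=\int_{N_\omega}k_s(x,z)\,dz,
\]
and let $\sigma^s_\omega\in\mathcal P$ have density $k_s(o,\cdot)/I_s(o)$ on $N_\omega$. The integrals $I_s(x)$ are finite. By the Borel--Cantelli lemma, $I_s(o)\to\infty$ as $s\downarrow\delta$ for almost every $\omega$. So the mass of $\sigma^s_\omega$ leaves every bounded set. Since the slope of $\log\psi$ tends to zero, for each $x\in X$ we obtain
\begin{equation}\label{eq:almost}
\int\Big|\frac{k_s(x,z)}{k_s(o,z)}-e^{-\delta b_z(x)}\Big|\,d\sigma^s_\omega(z)\longrightarrow0\qquad(s\downarrow\delta).
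\end{equation}

By weak-$*$ compactness in the dual of the separable space $L^1(\mu;C(\mathcal P))$, there are $s_n\downarrow\delta$ and a measure $\widetilde\mu$ with first marginal $\mu$ such that
\[
\int\Phi(\omega,\sigma_\omega^{s_n})\,d\mu\longrightarrow\int\Phi\,d\widetilde\mu\qquad\text{for all }\Phi\in L^1(\mu;C(\mathcal P)).
\]
Then $\sigma(\partial X)=1$ almost everywhere. By \eqref{eq:almost} with $x=g^{-1}o$, the total variation distance between $\sigma^s_{g\omega}$ and $g*\sigma^s_\omega$ tends to zero. Dominated convergence and the invariance of $\mu$ now show that $\widetilde\mu$ is invariant.

Finally, $\log I_s(go)$ is an invariant map, and $\log I_s$ is $(s+1)$-Lipschitz on $X$. A bounded difference of two identically distributed variables has mean zero. Hence $\E_\sQ[\log(I_s(ga_1o)/I_s(go))]=0$. By \eqref{eq:almost}, $I_s(x)/I_s(o)-Z_{\sigma^s_\omega}(x)\to0$ for every $x$. We obtain \eqref{eq:nodrift} by passing to the limit with
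\[
\Phi(\omega,\sigma)=\int\varphi(g)\log\frac{Z_\sigma(ga_1o)}{Z_\sigma(go)}\,dm_\omega(g),
\]
which belongs to $L^1(\mu;C(\mathcal P))$ by Lemma \ref{lem:radon}.
\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
We work on the extension of Proposition \ref{prop:PS}. Put
\[
\sigma^\xi=\rho(\xi,\cdot)^{-2\delta}\sigma,\qquad\tau_g=(g^{-1})_*\sigma^{g\infty}.
\]
Since $\nu^-$ has no atoms, $\sigma(\{g\infty\})=0$ almost everywhere, and $\tau_g$ is a Radon measure on $\R^{d-1}$. By \eqref{eq:conformal}, it is an invariant map up to a scalar factor. Lemma \ref{lem:minimal}, applied to $\supp\sigma$, shows that $\tau_g(B_r)>0$ for all $r>0$. Thus
\[
F(g)=\tau_g(B_1)\Big/\int(1+|u|^2)^{-\delta}\,d\tau_g(u)
\]
is an invariant map with values in $(0,\infty)$. By \eqref{eq:halfspace}, $Z_\sigma(ga_to)$ equals $e^{\delta t}\int(1+e^{2t}|u|^2)^{-\delta}\,d\tau_g(u)$ up to a factor independent of $t$. Therefore
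\begin{equation}\label{eq:shadow}
\frac{\tau_g(B_{e^{-t}})}{\tau_g(B_1)}=e^{-\delta t}\,\frac{F(ga_t)}{F(g)}\,\frac{Z_\sigma(ga_to)}{Z_\sigma(go)}.
\end{equation}

By the ergodic theorem and \eqref{eq:nodrift}, $\frac1n\log Z_\sigma(ga_no)$ converges to a bounded variable $D$ with $\E_\sQ D=0$. By stationarity, $\frac1n\log F(ga_n)\to0$ in probability. So \eqref{eq:shadow} shows that the averages of the nonnegative stationary sequence $\log\tau_g(B_{e^{-n}})-\log\tau_g(B_{e^{-n-1}})$ have almost sure limit $\delta-D$. Consider
\[
f_t=\log\frac{\tau_g(B_{e^{-t}})}{\lambda_g(B_{e^{-t}})}.
\]
This process has stationary increments, and $f_n/n\to\alpha-\delta+D$ by Proposition \ref{prop:exact}.

In a half-space chart where $g\infty$ is at infinity, the sets $gB_r$ are Euclidean balls centered at $g0$. By (F1), $f_t$ converges almost surely in $[-\infty,\infty)$ as $t\to\infty$. Thus $\alpha-\delta+D\le0$ almost surely. As $\E_\sQ D=0$ and $\delta\le\dim_P\Lambda=\alpha$, we get $\delta=\alpha$ and $D=0$. Now $f_n/n\to0$, so (F3) shows that the limit of $f_t$ is finite. For fixed $r\in\R$, the stationary process $f_{t+r}-f_t$ then tends to zero, and hence vanishes. Using rational $r$ and one-sided continuity, we conclude that $f_t$ is constant on $\R$.

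Fix typical $\omega$, $\sigma$ and $\xi$, and write $\lambda$ and $\tau$ for $M^\xi_\omega$ and $\sigma^\xi$ in a chart with $\xi=\infty$. By Lemma \ref{lem:stationary}, for $\lambda$-almost every $u$ there is $c(u)\in(0,\infty)$ such that
\begin{equation}\label{eq:balls}
\tau(B(u,r))=c(u)\,\lambda(B(u,r))\qquad\text{for all }r>0 .
\end{equation}
For two such points $u,u'$ at distance $a$,
\[
c(u)\lambda(B(u,r))\le\tau(B(u',r+a))\le c(u')\lambda(B(u,r+2a)).
\]
If $c(u)>c(u')$, then $\lambda(B(u,r))$ grows exponentially in $r$. But the ergodic theorem for the integrable sequence $(\Delta_{-n})$ shows that it grows at most polynomially. So $c$ is constant. By (F1), $\tau\ge c\lambda$, and then \eqref{eq:balls} forces $\tau=c\lambda$. In particular, $\sigma$ is equivalent to $\nu^+$.
\end{proof}

\section{The Dimension Drop}

Fix a hyperplane $Y\subset X$. Let $X_-$ be one of the two open half-spaces it bounds. Let $D_-$ and $D_+$ be the components of $\partial X\setminus\partial Y$, with $D_-$ on the side of $X_-$. The stabilizer $H<G$ of $X_-$ acts on $Y$ as $\Isom(Y)$. The orthogonal projection $\pr\colon D_+\to Y$ is an $H$-equivariant homeomorphism.

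Let $\Omega_Y$ be the set of $\omega$ for which $\Lambda_\omega$ meets both $D_-$ and $D_+$. For almost every $\omega$, the set $\{g\colon g\omega\in\Omega_Y\}$ is open and nonempty. By invariance and Fubini's theorem, $\mu(\Omega_Y)>0$.

\subsection{Crossing a hyperplane}

\begin{proposition}\label{prop:kernel}
Assume \textup{(B)}. For almost every $\omega\in\Omega_Y$, there is a real Borel function $f$ on $D_+$, not $\nu^+$-almost everywhere zero, such that
\[
\int_{D_+}|f|\,dM_\omega^\xi<\infty\quad\text{and}\quad\int_{D_+}f\,dM^\xi_\omega=0\qquad\text{for $\nu^-$-almost every $\xi\in D_-$.}
\]
\end{proposition}

\begin{proof}
Let $E_Y$ be the set of pairs $e=(x,y)$ with $q(x,y)>0$, $x\in X_-$ and $y\notin X_-$. Let $z_e$ be the point where the segment $[x,y]$ meets $Y$. Take a ball $A\subset Y$, and let $A'$ be its $1$-neighborhood in $X$. A segment of length $t$ has a $1$-dense subset with at most $1+t$ points. So the isometries that move it to meet $A$ have Haar measure at most $(1+t)\vol(A')$. By \eqref{eq:campbell} and (B),
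\begin{equation}\label{eq:crofton}
\int\#\{e\in E_Y\colon z_e\in A\}\,d\mu\le\vol(A')\,\E\sum_{y\colon q(o,y)>0}(1+d_X(o,y))<\infty .
\end{equation}

Every path from $D_-$ to $D_+$ has a first exit from $X_-$. Selecting the time just before this exit and using the Markov property, we get
\begin{equation}\label{eq:factor}
M_\omega|_{D_-\times D_+}=\sum_{e\in E_Y}\beta_e^-\otimes\beta_e^+ .
\end{equation}
Here, for $e=(x,y)$, the measure $\beta^+_e$ is the restriction of $\nu^+_y$ to $D_+$, and
\[
\beta_e^-(\cdot)=q(x,y)\,\PP_x\big(w_n\in X_-\text{ for all }n\le0,\ w_{-\infty}\in\cdot\cap D_-\big).
\]
Let $\beta=M_\omega(D_-\times\cdot)$ on $D_+$. For $\omega\in\Omega_Y$, this is a nonzero Radon measure equivalent to $\nu^+|_{D_+}$. In particular, it has no atoms.

Let $\phi_e$ be the density of $\beta_e^-(D_-)\beta_e^+$ with respect to $\beta$, so that $\sum_e\phi_e=1$. Put $c_e=\int\phi_e\,d\beta<\infty$, and remove from $E_Y$ the edges with $c_e=0$. Define
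\[
K_\omega\colon\ell^2(E_Y)\to L^2(D_+,\beta),\qquad K_\omega v=\sum_ev_ec_e^{-1/2}\phi_e .
\]
By convexity, $|K_\omega v|^2\le\sum_e|v_e|^2\phi_e/c_e$. Hence $\|K_\omega\|\le1$.

We claim that the $H$-invariant set $\Omega'\subset\Omega_Y$ on which $K_\omega$ has dense range is null. On $\Omega'$, the partial isometry $U$ in the polar decomposition of $K_\omega$ satisfies $UU^*=1$. It is the strong limit of $K_\omega(K_\omega^*K_\omega+\epsilon)^{-1/2}$ as $\epsilon\downarrow0$, so it depends measurably and $H$-equivariantly on $\omega$. Let $u_e$ be the image under $U$ of the basis vector at $e$. Then $\|u_e\|\le1$, and for Borel $B\subset D_+$,
\begin{equation}\label{eq:trace}
\sum_e\int_B|u_e|^2\,d\beta=\operatorname{Tr}(\mathbf 1_BUU^*\mathbf 1_B)=\dim L^2(B,\beta).
\end{equation}
Consider the $H$-invariant measure on $Y\times Y$ given by
\[
\Pi=\int_{\Omega'}\sum_e\delta_{z_e}\otimes\pr_*(|u_e|^2\beta)\,d\mu .
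\]
By \eqref{eq:crofton}, $\Pi(A\times Y)<\infty$ for all balls $A$. Lemma \ref{lem:mtp} and \eqref{eq:trace} give
\[
\int_{\Omega'}\dim L^2(\pr^{-1}A,\beta)\,d\mu=\Pi(Y\times A)<\infty .
\]
Since $\beta$ is nonzero and has no atoms, the integrand is infinite at each $\omega$ once $A$ is large enough. Hence $\mu(\Omega')=0$.

For $\omega\in\Omega_Y\setminus\Omega'$, take a nonzero real $f\in L^2(D_+,\beta)$ orthogonal to all $\phi_e$. Let $A$ be a Borel set with compact closure in $D_-$. By Lemma \ref{lem:radon},
\[
\int_{A\times D_+}|f(\eta)|\,dM_\omega\le M_\omega(A\times D_+)^{1/2}\|f\|_{L^2(\beta)}<\infty .
\]
By \eqref{eq:factor}, $\int_{A\times D_+}f(\eta)\,dM_\omega=\sum_e\beta^-_e(A)\int f\,d\beta_e^+=0$. As $A$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Uniqueness for Riesz potentials}
The next lemma is a form of a classical theorem of M.~Riesz \cite{Rie}. The hypothesis on the dimension is needed only for those exponents where the kernel is polyharmonic.

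\begin{lemma}\label{lem:riesz}
Let $S\subset\partial X$ be a round sphere of dimension $k\ge1$, and let $s>0$. Let $\theta$ be a finite signed measure on a compact set $K\subset S$ with $\dim_HK\le s$. If $\int\rho(\xi,\eta)^{-2s}\,d\theta(\eta)=0$ for all $\xi$ in a nonempty open subset of $S\setminus K$, then $\theta=0$.
\end{lemma}

\begin{proof}
Project $S$ stereographically from a point of the open set. After multiplying $\theta$ by a positive continuous function, we may assume that $K\subset\R^k$ and that
\[
F(x)=\int|x-y|^{-2s}\,d\theta(y)
\]
vanishes for large $|x|$. The Laplacian of $|x|^{-a}$ is $a(a+2-k)|x|^{-a-2}$.

Suppose first that $k-2s$ is not a positive even integer. Repeated differentiation gives $\int|x-y|^{-2s-2j}\,d\theta(y)=0$ for all integers $j\ge0$ and all large $|x|$. By the Weierstrass theorem, the image of $\theta$ under $y\mapsto|x-y|-|x|$ is zero. Letting $x\to\infty$ along rays shows that all one-dimensional projections of $\theta$ vanish. So the Fourier transform of $\theta$ vanishes.

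Now suppose that $k-2s=2j$ for an integer $j\ge1$. Then $\dim_HK<k-1$, so $\R^k\setminus K$ is connected and has full measure. Since $F$ is analytic there, $F=0$ almost everywhere. The locally integrable kernel $|x|^{2j-k}$ is a nonzero multiple of a fundamental solution of the $j$-th power of the Laplacian. Applying this operator to $F$ gives $\theta=0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:atoms}, we may assume that $\nu^\pm$ have no atoms. By Proposition \ref{prop:exact}, $\nu^+$ is exact dimensional with deterministic dimension $\alpha>0$. In particular, $\alpha\le\dim_H\Lambda\le\dim_P\Lambda$.

Suppose that $\alpha=\dim_P\Lambda$. Take a typical $\omega\in\Omega_Y$. Let $\sigma$ be given by Theorem \ref{thm:rigid}, and $f$ by Proposition \ref{prop:kernel}. Then $\theta=f\sigma|_{D_+}$ is a nonzero signed measure, and it is finite because $\rho\le2$. It is carried by $K=\Lambda\cap\overline{D_+}$, and $\dim_HK\le\alpha$. The function
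\[
\xi\longmapsto\int\rho(\xi,\eta)^{-2\alpha}\,d\theta(\eta)
\]
is real-analytic on $D_-$ and vanishes $\nu^-$-almost everywhere there. By Lemma \ref{lem:minimal}, it vanishes on the nonempty set $\Lambda\cap D_-$. By Lemma \ref{lem:analytic}, it vanishes on a nonempty open subset of $S\cap D_-$, where $S$ is a round sphere containing $\Lambda$. Lemma \ref{lem:riesz} now gives $\theta=0$, a contradiction.
\end{proof}

\section{Point Processes, Percolations and Circle Packings}

In this section $q$ is the adjacency matrix of a connected graph. It is symmetric, and the moment conditions in (A) and (B) coincide.

\begin{proof}[Proof of Theorem \ref{thm:voronoi}]
Under the Palm measure, the Delaunay graph is a connected, ergodic, unimodular network \cite[Section 6]{Sak24}. Condition (B) is our hypothesis. Paquette \cite[Corollary 1.10]{Paq} proved that the walk has positive speed in $X$ whenever the degree of $o$ and the volume of its cell have finite Palm expectation. The expected volume of the cell is the reciprocal of the intensity. So Theorem \ref{thm:main} applies. An exact dimensional measure of dimension less than $d-1$ is carried by a Lebesgue null set.
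\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perc}]
We may take the free orbit to be $\Gamma o$. By the mass-transport principle on $\Gamma$, the cluster $C$ conditioned to be infinite is unimodular. It is ergodic by the ergodicity and indistinguishability assumptions \cite[Section 5]{Sak24}. Its degrees and edge lengths are bounded. The orbit map is a quasi-isometric embedding, so the speed in $X$ is positive. Since $\supp\nu_\omega\subset L(C)$, Theorem \ref{thm:main} gives the first assertion.

If the infinite cluster is unique, its limit set $L$ is a random closed subset of $L(\Gamma o)$ with $\Gamma$-invariant law and at least two points. Let $\gamma\in\Gamma$ be loxodromic. The distance from its attracting fixed point to $\gamma^nL$ tends to zero, while its law does not depend on $n$. So this fixed point lies in $L$ almost surely. Such points are dense in $L(\Gamma o)$, and hence $L=L(\Gamma o)$. This set is Ahlfors regular \cite{Sul}, so its Hausdorff and packing dimensions agree.
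\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:packing}]
By \cite{AHNR}, the triangulation has a circle packing whose carrier is the unit disc, and the walk on the hyperbolic centers of the circles has positive hyperbolic speed. The packing is unique up to isometries of $\HH^2$ \cite{Sch}. Place the center of the root circle at $o$ and apply a uniformly random element of $O(2)$. By uniqueness, $G$-invariant functions of the embedded graph are functions of the abstract triangulation. So the hyperbolic centers form an ergodic unimodular network.

If the root circle has hyperbolic radius $r$, each neighboring circle subtends an angle of at most $2\arcsin(e^{-r})$ at $o$. These circles surround $o$, so $r\le\log\deg(o)$. By mass transport,
\[
\E\sum_{y\sim o}d_X(o,y)=2\,\E[r\deg(o)]\le2\,\E[\deg(o)^2]<\infty .
\]
Thus Theorem \ref{thm:main} applies.
\end{proof}

\section{A Locally Finite Network Without Dimension Drop}

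Let $\Gamma$ be a torsion-free cocompact lattice and $V=\Gamma o$. The discretization of Brownian motion by Lyons and Sullivan \cite{LS}, in the form given by Ballmann and Ledrappier \cite{BL}, provides a symmetric probability measure on $\Gamma$ with full support and finite first moment whose harmonic measure is Lebesgue measure. Let $q_0>0$ be the corresponding transition matrix on $V$.

In this section we write $M(q)$ for the current of the weights $q$. The current $M(q_0)$ is Radon, $\Gamma$-invariant and equivalent to $\Leb\otimes\Leb$. By Hopf's theorem, $\Gamma$ acts ergodically on $\partial^2X$ in this measure class. Hence $M(q_0)$ is a multiple of the Liouville current
\[
\mathcal L=\rho^{-2(d-1)}\Leb\otimes\Leb .
\]

Fix $R_0$ such that the pairs at distance at most $R_0$ form a connected graph on $V$. Call symmetric weights $q$ on $V$ \emph{admissible} if $1\le\pi\le2$ and $q\ge q_0$ on all these pairs, including the loops. Since $\Gamma$ is nonamenable and the loops have weight bounded below, there is $c_0>0$ such that every admissible Markov operator has norm at most $1-c_0$ on $\ell^2(\pi)$. As $V$ grows at most exponentially, there are $a,C>0$ such that all admissible weights satisfy
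\begin{equation}\label{eq:gap}
e(o)\ge c_0,\qquad\PP_o\big(d_X(o,w_n)\le2an\big)\le Ce^{-an}.
\end{equation}

\subsection{Moving long edges to a sparse set}
By residual finiteness, choose strictly decreasing normal subgroups $\Gamma=\Gamma_0>\Gamma_1>\cdots$ of finite index, and put $V_k=\Gamma_ko$. For a function $q$ on $V\times V$ invariant under some $\Gamma_k$, let $\|q\|$ be the average of $\sum_y|q(x,y)|(1+d_X(x,y))$ over $x\in\Gamma_k\backslash V$. This does not depend on the choice of $k$.

\begin{proposition}\label{prop:induction}
There are admissible $\Gamma_k$-invariant weights $q_k$, starting with $q_0$, and numbers $R_k<\infty$ and $A_k\in[1,2)$, such that:
\begin{itemize}
\item[(i)] $q_k>0$ on $V_k\times V_k$, and outside this set $q_k(x,y)=0$ whenever $d_X(x,y)>R_k$.
\item[(ii)] $\pi_k\le A_k$ and $M(q_k)=A_kM(q_0)$.
\item[(iii)] $q_{k+1}(x,\cdot)=q_k(x,\cdot)$ for $x\notin V_k$, and $\|q_{k+1}-q_k\|\le2^{-k}$.
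\end{itemize}
\end{proposition}

\begin{proof}
Start with $A_0=1$. Given $q=q_k$, write $S=V_{k+1}$. The \emph{trace} of $q$ on $S$ is
\[
c(u,v)=\sum\frac{q(x_0,x_1)\cdots q(x_{n-1},x_n)}{\pi(x_1)\cdots\pi(x_{n-1})}\qquad(u,v\in S),
\]
where the sum is over paths from $x_0=u$ to $x_n=v$ with $n\ge1$ and $x_1,\dots,x_{n-1}\notin S$. We extend $c$ by zero to $V\times V$.

The walk projects to a finite irreducible chain on $\Gamma_{k+1}\backslash V$, so it visits $S$ infinitely often in both time directions. The successive visits form the walk with weights $c$, and $\sum_vc(u,v)=\pi(u)$. Kac's formula and the triangle inequality give $\|c\|\le\|q\|$. In the definition of the current, we may select the first of the visits to $S$ that are closest to $o$. This shows that $M(c)=M(q)$.

Choose a $\Gamma_{k+1}$-equivariant map $s\colon V_k\setminus S\to S$. Let $\epsilon>0$ satisfy $A_{k+1}:=(1+\epsilon)^3A_k<2$, and let $R\ge R_k$ exceed all the distances $d_X(x,s(x))$. Call a pair \emph{long} if its length exceeds $R$ and it is not in $S\times S$. By (i), long pairs of positive weight lie in $V_k\times V_k$. For $x\in V_k\setminus S$, put
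\[
r(x)=\sum_{y\colon d_X(x,y)>R}q(x,y).
\]
There are finitely many orbits of such $x$, and $q(x,s(x))>0$. So for large $R$ we have $r(x)\le\epsilon q(x,s(x))$ for all of them.

Obtain $q'$ from $q$ by setting the weights of long pairs to zero, and adding $r(x)$ to the weights of $(x,s(x))$ and $(s(x),x)$. This leaves $\pi$ unchanged outside $S$. Let $c'$ be the trace of $q'$, and let $c^R$ be the part of $c$ coming from paths with no long step. In a path contributing to $c'$, only the first and last steps can have gained weight. Therefore
\[
c^R\le c'\le(1+\epsilon)^2c .
\]
Define
\[
q_{k+1}=q'+\big((1+\epsilon)^3c-c'\big),\qquad R_{k+1}=R.
\]
The added term is positive on $S\times S$ and zero elsewhere. So (i) holds, and the trace of $q_{k+1}$ on $S$ is exactly $(1+\epsilon)^3c$. Hence $\pi$ is multiplied by $(1+\epsilon)^3$ on $S$ and is unchanged elsewhere, and $M(q_{k+1})=(1+\epsilon)^3M(q)$. This gives (ii). No pair of length at most $R$ has lost weight, so $q_{k+1}$ is admissible.

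The weights at vertices outside $V_k$ have not changed. Finally,
\[
\|q_{k+1}-q\|\le\|q'-q\|+\big((1+\epsilon)^3-1\big)\|c\|+\|c-c^R\| .
\]
The first and last terms tend to zero as $R\to\infty$, by dominated convergence. Choosing $\epsilon$ small and then $R$ large gives (iii).
\end{proof}

\subsection{The limiting network}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $(\gamma_k\Gamma_k)_k$ be a Haar-random element of the compact group $\varprojlim\Gamma/\Gamma_k$, and let $Q_k$ be the translate of $q_k$ by $\gamma_k$. The sets $\gamma_kV_k$ decrease, and the $k$-th contains a given vertex with probability $1/[\Gamma:\Gamma_k]$. So almost surely their intersection is empty. By (i) and (iii), each row $Q_k(x,\cdot)$ is eventually constant and finitely supported. The limit $Q_\infty$ is therefore admissible, and every vertex has finitely many neighbors.

The group $\Gamma$ has dense image in the compact group, so it acts ergodically. Thus each $Q_k$, $0\le k\le\infty$, is $\Gamma$-invariant and ergodic, and hence defines an ergodic unimodular network. By (iii), $Q^*=\sup_kQ_k$ satisfies
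\[
\E\sum_yQ^*(o,y)(1+d_X(o,y))<\infty .
\]
Together with \eqref{eq:gap}, this shows that all these networks satisfy (A). Let $\nu_k$ be the harmonic measure of $Q_k$ seen from $o$.

We claim that $\nu_k\to\nu_\infty$ weakly, in probability. By Lemma \ref{lem:zeroone} and $\pi\ge1$, the annealed probability that $d_X(w_n,w_{n+1})>an$ is at most
\[
\E\sum_yQ^*(o,y)\mathbf 1\{d_X(o,y)>an\}.
\]
This bound is summable in $n$ and independent of $k$. Combine it with \eqref{eq:gap}. Outside an event whose probability tends to zero as $N\to\infty$, uniformly in $k\le\infty$, every segment $[w_n,w_{n+1}]$ with $n\ge N$ stays at distance at least $an$ from $o$. In that case, $w_N$ is within Euclidean distance $O(e^{-aN})$ of $w_{+\infty}$ in the closed ball. On the other hand, for fixed $N$ the quenched laws of $w_N$ for $Q_k$ and $Q_\infty$ almost surely agree for large $k$. The claim follows. Pass to a subsequence along which the convergence is almost sure.

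By \eqref{eq:lower}, \eqref{eq:gap} and (ii), there is a constant $C'$ such that $\nu_k\otimes\nu_k\le C'\mathcal L$ on $\partial^2X$ for all finite $k$. Hence
\[
\nu_\infty\otimes\nu_\infty\le C'\mathcal L\qquad\text{on }\partial^2X .
\]
By Lemma \ref{lem:atoms}, which does not use (B), the measure $\nu_\infty$ has no atoms. So for each $\eta\in\partial X$ there is a compact set of positive $\nu_\infty$-measure not containing $\eta$. The last inequality then bounds $\nu_\infty$ by a multiple of Lebesgue measure near $\eta$. By compactness, $\nu_\infty$ has a bounded density.
\end{proof}

\end{document}
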